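\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}

\begin{document}
\title[Hilbert functions on smooth complete intersections]{Hilbert functions and local cohomology on smooth complete intersections}
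\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eisenbud-Green-Harris conjecture, recently proved in characteristic zero, describes the Hilbert functions of the ideals which contain a complete intersection of given degrees. We solve the corresponding problem for smooth complete intersections of any codimension and multidegree. The answer is given by lex-ideals plus powers of the middle variables, and the same ideals yield sharp upper bounds for all local cohomology modules. More generally, we show how the position of the powers depends on the codimension of the singular locus. The main tool is a hyperplane restriction theorem for linear forms with coefficients in a division ring.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R=K[X_1,\dots,X_n]$ be a polynomial ring over a field of characteristic zero, let $\mm$ be its graded maximal ideal, and write $h^i(M)_j=\dim H^i_\mm(M)_j$. By Macaulay's theorem \cite{Ma}, every homogeneous ideal $I$ has the Hilbert function of a lex-ideal $I^{\rm lex}$, and Sbarra \cite{Sb} proved that $h^i(R/I)_j\le h^i(R/I^{\rm lex})_j$. Sbarra and Strazzanti \cite{SbSt} showed that these bounds are rigid: if one local cohomology module attains them, so do all the later ones. Extremal ideals are thus very special, and one would like to know what replaces $I^{\rm lex}$ when the subscheme defined by $I$ is known to lie on a given kind of variety.

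Suppose that $I$ contains a complete intersection $\ff$ of degrees $2\le d_1\le\dots\le d_c$. Eisenbud, Green and Harris \cite{EGH} conjectured that $I$ has the Hilbert function of a lex-ideal plus $(X_1^{d_1},\dots,X_c^{d_c})$; see \cite{CaDeSb} for a survey. The conjecture was recently proved in characteristic zero by OpenAI \cite{OA1}, together with its analogue for Betti numbers \cite{OA2}. The analogue for local cohomology then follows from the work of Caviglia and Sbarra \cite{CaSb}. These bounds depend only on the degrees, and they are attained on a multiple linear space. Irreducible and smooth complete intersections are known to obey stronger restrictions. Examples are Max Noether's theorem on plane curves \cite{Ha}, the connectedness of the numerical character \cite{GrPe}, Lazarsfeld's gonality bound \cite{La1}, and the divisibility of degrees imposed by the Lefschetz theorem.

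In this paper we determine all such restrictions on Hilbert functions. For an integer $s$ with $0\le 2s\le n-c$, set
\[
T_s=R/(X_{s+1}^{d_1},\dots,X_{s+c}^{d_c}).
\]
Our main result, Theorem \ref{main}, is the following. \emph{If the singular locus of $R/\ff$ has codimension at least $2s$, then for every homogeneous ideal $I\supseteq\ff$ there is a lex-ideal $L$ of $T_s$ such that $R/I$ and $T_s/L$ have the same Hilbert function and}
\[
h^i(R/I)_j\le h^i(T_s/L)_j\qquad\text{\emph{for all $i$ and $j$.}}
\]
For $s=1$ it is enough that $\ff$ be geometrically prime. Conversely, there is a single such $\ff$ for which every $L$ occurs, with equality for all $i$ and $j$, see Proposition \ref{sharp}. Taking $s=\lfloor (n-c)/2\rfloor$, we obtain the classification of the Hilbert functions of ideals containing a smooth complete intersection, see Corollary \ref{smooth}. The case $s=0$ is the known one of \cite{OA1} and \cite{CaSb}.

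The rings $T_s$ are all isomorphic, and only their lexicographic orders differ. For $s>0$ they have ideals which grow more slowly than their lex-ideals. Hence it does not suffice to find a monomial ideal containing the powers and apply the Clements-Lindstr\"om theorem \cite{ClLi}.

From \cite{OA1} we take the idea of writing the equations, from the highest degree down, as powers of commuting linear forms with coefficients in a division ring. We also follow that paper in adding powers two at a time by means of curves, and in recording each step by quadratic relations. The construction of \cite{OA1} is made for linear systems without base points, and we do not use its results. Our proof has three new ingredients. Theorem \ref{roots} extracts roots in the presence of a base locus, under a divisibility condition on Euler characteristics. Proposition \ref{lefschetz} derives this condition from the hypothesis on the singular locus. Proposition \ref{restriction} shows that a suitable root behaves like the generic linear form in Green's restriction theorem \cite{Gr}.

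Section 1 collects what we need about lex-ideals and division rings. Roots are constructed in Section 2. In Section 3 we introduce anisotropic complete intersections and bound the growth of their ideals. The last section contains the main theorem, its sharpness and some consequences.

\section{Preliminaries}

Throughout, $\ff=(f_1,\dots,f_c)$ is generated by a homogeneous regular sequence of degrees $2\le d_1\le\dots\le d_c$, with $c\geq 1$. We fix $s$ with $0\le 2s\le n-c$, put $e=n-c-s$, and consider the condition
\begin{equation}\label{hyp}
R/\ff \text{ satisfies Serre's condition } (R_{2s-1}),\quad\text{or}\quad s=1 \text{ and $\ff$ is geometrically prime.}
\end{equation}
For $s=0$ this condition is empty.

\subsection{Lex-ideals}
Given $b_1,\dots,b_r\in\{1,2,\dots,\infty\}$, in any order, let
\[
T=T(b_1,\dots,b_r)=K[X_1,\dots,X_r]/(X_i^{b_i}: b_i<\infty).
\]
Thus $T_s=T(\infty^s,d_1,\dots,d_c,\infty^e)$, where exponents denote repetition. We order the non-zero monomials of $T$, of all degrees, by comparing exponent vectors lexicographically. A \emph{segment} is a set consisting of the largest monomials of some degree, and a \emph{lex-ideal} is an ideal spanned by segments. By looking at the first exponent in which two monomials differ, one sees that
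\begin{equation}\label{greedy}
\text{if $v\ge u$ and $\deg v\ge\deg u$, then the largest divisor of $v$ of degree $\deg u$ is $\ge u$.}
\end{equation}
Hence the multiples of degree $j+1$ of the segment of size $p$ in $T_j$ form a segment, whose size we denote by $\phi_j(p)$. Integers $0\le p_j\le\dim T_j$ are the Hilbert function of a lex-ideal if and only if $p_{j+1}\ge\phi_j(p_j)$ for all $j$.

The next lemma is a variant of a familiar argument, cf. \cite{Gr}, \cite{HePo} and \cite{CaKu}.

\begin{lemma}\label{numerical}
Let $T'=T(b_1,\dots,b_r)$ and $T=T(b_1,\dots,b_r,d)$, with $2\le d<\infty$, and let $\phi'$ and $\phi$ be their growth functions. Suppose that $0\le p_a\le\dim T'_{j-a}$ for $0\le a<d$, and that $p_{a-1}\ge\phi'_{j-a}(p_a)$ for $1\le a<d$. Then
\[
\phi_j(p_0+\dots+p_{d-1})\le\phi'_j(p_0)+p_0+\dots+p_{d-2}.
\]
\end{lemma}

\begin{proof}
Let $t$ be the last variable, and let $P_a\subseteq T'_{j-a}$ be the segment of size $p_a$. Write the segment of size $\sum p_a$ in $T_j$ as $L=\bigcup L_at^a$, where $L_a\subseteq T'_{j-a}$ is a segment of size $l_a$.

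Suppose that $p_a>l_a$, and pick $u\in P_a\setminus L_a$. If $a'<a$ and $v\in L_{a'}$, then $vt^{a'}>ut^a$, hence $v>u$. By \eqref{greedy}, $v$ is a multiple of an element of $P_a$, so $v\in P_{a'}$ by hypothesis. Thus $p_a>l_a$ implies $p_{a'}\ge l_{a'}$ for all $a'<a$. Since $\sum p_a=\sum l_a$, we get $p_0\ge l_0$ and $p_{d-1}\le l_{d-1}$.

A monomial of $T_1L$ which is divisible by $t$ belongs to $tL$. Therefore $T_1L$ contains at most $\phi'_j(l_0)+l_0+\dots+l_{d-2}$ monomials, and the inequality follows.
\end{proof}

\subsection{Coefficients in a division ring}\label{coeff}
From here to the end of Section 3 we assume $K=\CC$, and all division rings contain $\CC$ in their centre. They need not be finite over the centre. Modules are left modules, and dimensions are taken over the division ring.

Let $\Delta$ be a division ring with centre $k$. An \emph{extension} of $\Delta$ is a division ring $\Delta'\supseteq\Delta$ whose centre contains $k$. Recall that elements of the centralizer of $\Delta$ in $\Delta'$ which are linearly independent over $k$ are linearly independent over $\Delta$.

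If $B$ is a finitely generated commutative $k$-algebra, then $\Delta\otimes_kB$ is Noetherian. For graded $B$, we say that a graded $\Delta\otimes B$-module has \emph{lex growth of type $T$} if it has the Hilbert function of $T$, and each of its graded submodules has the Hilbert function of a lex-ideal of $T$.

A \emph{$\Delta$-sheaf} on a quasi-projective $k$-scheme $V$ is a quasi-coherent, locally finitely generated $\Delta\otimes_k\OO_V$-module. Schemes over a subfield of $k$ are tacitly extended to $k$. We write $G_\Delta(V)$ for the Grothendieck group of $\Delta$-sheaves, which is a module over the Grothendieck ring $K^0(V)$ of vector bundles. The following standard facts hold with their usual proofs, cf. \cite{ArZh} and \cite[\S\S5--7]{Qu}.

\smallskip
{\bf (a)} Serre's finiteness and vanishing theorems hold. In particular we have push-forwards along projective morphisms, the projection formula and Euler characteristics $\chi$.

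{\bf (b)} If $V'\subseteq V$ is closed, then $G_\Delta(V')\to G_\Delta(V)\to G_\Delta(V\setminus V')\to0$ is exact. Pull-back to the total space of a vector bundle is surjective.

{\bf (c)} Let $\Omega$ be a geometrically integral $k$-variety. The simple Noetherian ring $\Delta\otimes k(\Omega)$ has a simple Artinian ring of fractions $\Delta(\Omega)$, which is a division ring if $\Omega$ is an affine space. We normalize lengths so that $\dim\Delta(\Omega)=1$. If $V\to\Omega$ is projective with generic fibre $V_0$, then Ore localization gives a surjection $G_\Delta(V)\to G_{\Delta(\Omega)}(V_0)$.

\smallskip
The letter $W$ always denotes a finite product, possibly with no factors, of embedded projective schemes. A class $\Gamma\in G_\Delta(W)$ has a Hilbert polynomial $\chi(\Gamma(\mathbf i))$, with one variable for each factor.

If $x$ is the class of a line bundle, then $1-x$ is nilpotent, so
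\[
[d]_x=1+x+\dots+x^{d-1}
\]
is invertible in $K^0\otimes\QQ$, and its inverse is a polynomial in $x$. For $x=[\OO_V(-1)]$ we write $[d]_V$, and we use the same symbol for pull-backs. If $V$ is a factor of $W$, then the Hilbert polynomial of $\Gamma/[d]_V$ is a linear function of that of $\Gamma$.

\begin{lemma}\label{laurent}
The Hilbert polynomial of a $\Delta((\eta))$-sheaf on a $k$-scheme $W$ is that of a $\Delta$-sheaf on $W$.
\end{lemma}

\begin{proof}
Let $S$ be the multigraded coordinate ring of $W$. Represent the sheaf by $F((\eta))/E$, where $F$ is a free $\Delta\otimes S$-module and series are formed degree by degree. The reduction of $E\cap F[[\eta]]$ modulo $\eta$ is a submodule of $F$ with the Hilbert function of $E$.
\end{proof}

\section{Roots of generic forms}

In this section $\Delta$ is a division ring with centre $k$, and $d\ge2$. For an extension $\Delta'$, we write $k'$ for its centre and $Z$ for the centralizer of $\Delta$ in $\Delta'$.

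We begin with curves. The link between bundles on curves and linearizations of forms goes back to \cite{VdB}. The construction below is in the spirit of Schofield's localizations of hereditary rings \cite{Sc}, and tilting along the curve factors of a product appears in \cite{Li}.

Let $C$ be a geometrically integral embedded projective curve over $k$. For $\Gamma\in G_\Delta(C)$, define rational numbers $\rk\Gamma$ and $\eps(\Gamma)$ by
\[
\chi(\Gamma(i))=\rk\Gamma\cdot\chi(\OO_C(i))+(\eps(\Gamma)-\rk\Gamma)\deg C .
\]

\begin{lemma}\label{tilt}
Let $A$ be the coordinate ring of $C$, and let $u,v\in A_1$ have no common zero. Suppose that $\eps$ takes integer values. Then there are an extension $\Delta'$ and a graded $k[u,v]$-algebra homomorphism $A\to Z[u,v]$ with the following property. For every $W$ over $k$, the Hilbert polynomial of any $\Delta'$-sheaf on $W$ equals $\eps({\rm pr}_{C*}(\Gamma\otimes\OO_W(\mathbf i)))$ for some $\Gamma\in G_\Delta(C\times W)$.
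\end{lemma}

\begin{proof}
Write $\OO=\Delta\otimes\OO_C$, so that $\eps(\OO(i))=i+1$. The rank of a sheaf is the non-negative integer $\eps(\Gamma(1))-\eps(\Gamma)$, and sheaves of rank zero have $\eps\ge0$. Since $\OO(i)$ is torsion-free over $\PP^1$ via $(u:v)$, its non-zero subsheaves have positive rank. Hence its proper quotients have rank zero.

Let $\mathcal T$ be the class of sheaves all of whose quotients have $\eps\ge0$. It contains $\OO(i)$ for $i\ge-1$, and it is closed under quotients and extensions. So every sheaf $\Gamma$ has a largest subsheaf $\Gamma^+$ in $\mathcal T$, and $\mathcal T$ forms a torsion pair with $\mathcal F=\{\Gamma:\Gamma^+=0\}$. On the subsheaves of a given sheaf $\eps$ is bounded above, since rank and $h^0$ are bounded. A subsheaf on which $\eps$ is maximal lies in $\mathcal T$. Therefore $\eps\le0$ on $\mathcal F$.

Let $\mathcal A$ be the tilt at this torsion pair \cite[Ch.~I]{HRS}. This is the abelian category of objects of the derived category with $H^{-1}\in\mathcal F$, $H^0\in\mathcal T$ and no other cohomology. For $m\gg0$, the pair $(u^m,v^m)$ embeds a given sheaf $\Gamma$ in $\Gamma(m)^2\in\mathcal T$. Consequently every object of $\mathcal A$ is represented by a two-term complex of sheaves in $\mathcal T$, and so is a quotient in $\mathcal A$ of such a sheaf.

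The function $\eps$ is additive and non-negative on $\mathcal A$. Let $\mathcal C$ be the quotient of $\mathcal A$ by the Serre subcategory $\{\eps=0\}$. As $\eps(\OO)=1$, the object $\OO$ is simple in $\mathcal C$, and $\Delta'=\End_{\mathcal C}(\OO)^{\rm op}$ is an extension of $\Delta$. The monomials in $u,v$ give exact sequences $0\to\OO(-1)^i\to\OO^{i+1}\to\OO(i)\to0$ in $\mathcal A$, and $\OO(-1)=0$ in $\mathcal C$. Hence
\[
\textstyle\bigoplus_{i\ge0}\Hom_{\mathcal C}(\OO,\OO(i))=\Delta'[u,v].
\]
Right multiplication by $\Delta\otimes A$ acts on this module by $\Delta'[u,v]$-linear maps. This gives a ring homomorphism $\Delta\otimes A\to\Delta'[u,v]$, which maps $A$ to $Z[u,v]$.

Let $S$ be the multigraded coordinate ring of $W$. Represent a $\Delta'$-sheaf by $N=(\Delta'\otimes F)/(r_1,\dots,r_m)$, where $F$ is a free $S$-module and $r_l$ has degree $\mathbf a_l$. Each $r_l$ is a morphism $\OO\to\OO\otimes F_{\mathbf a_l}$ in $\mathcal C$. Its image comes from a subobject in $\mathcal A$, so it is also the image of a map of sheaves $\Gamma_l\to\OO\otimes F_{\mathbf a_l}$ with $\Gamma_l\in\mathcal T$. These maps induce
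\[
\psi\colon \mathcal G=\textstyle\bigoplus_l\Gamma_l\otimes S(-\mathbf a_l)\longrightarrow\OO\otimes F,
\]
and $\dim N_{\mathbf i}$ is the value of $\eps$ on the cokernel of $\psi_{\mathbf i}$ in $\mathcal A$. If $\mathcal K$ is the sheaf kernel of $\psi$, then the kernel of $\psi_{\mathbf i}$ in $\mathcal A$ is $\mathcal K_{\mathbf i}^+$. Thus
\[
\dim N_{\mathbf i}=\eps(\OO\otimes F_{\mathbf i})-\eps(\mathcal G_{\mathbf i})+\eps(\mathcal K_{\mathbf i}^+).
\]
Now $\bigoplus\mathcal K_{\mathbf i}^+$ is an $\OO\otimes S$-submodule of $\mathcal G$, hence finitely generated. The three modules on the right therefore define $\Delta$-sheaves on $C\times W$, and their alternating sum is the required class.
\end{proof}

Next we pass from a plane curve to a cover of it which is defined by quadrics.

\begin{lemma}\label{gate}
Let $C$ be the plane curve $aw^d=\psi(u,v)$ over $k$, where $a\ne0$, the form $\psi$ has $d$ distinct roots, and $\psi(1,0)\ne0$. Suppose that $\chi(\Gamma/[d]_C)\in\ZZ$ for all $\Gamma\in G_\Delta(C)$. Then there are an extension $\Delta'$, a standard graded $k'$-algebra $A$ which is defined by quadrics and finite over $k'[u,v]$, an element $w\in A_1$ with $aw^d=\psi(u,v)$, and a graded $k'[u,v]$-algebra homomorphism $A\to Z[u,v]$. Moreover, for every $W$ over $k$, the Hilbert polynomial of any $\Delta'$-sheaf on $W$ equals $\chi(\Gamma\otimes\OO_W(\mathbf i)/[d]_C)$ for some $\Gamma\in G_\Delta(C\times W)$.
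\end{lemma}

\begin{proof}
On Hilbert polynomials, multiplication by $[d]_C$ sends $i+1$ to $\chi(\OO_C(i))$ and $1$ to $d$. Hence $\chi(\Gamma/[d]_C)=\eps(\Gamma)$.

Over a splitting field write $\psi=\psi_0\prod(u-\theta_iv)$. Eliminating $u$ and $v$ from the equations $y_i^d=u-\theta_iv$ gives a smooth complete intersection curve $C_0\subseteq\PP^{d-1}$, defined by $d-2$ forms of degree $d$. The $d$th Veronese subring $A_0$ of its coordinate ring is a quotient of the $d$th Veronese subring of a polynomial ring by elements of degree one, so it is defined by quadrics. It is finite over the polynomial ring in $u,v$, and it contains $w_0=\prod y_i$, which satisfies $\psi_0w_0^d=\psi$.

The group $G=\mu_d^d/\mu_d$ acts on $A_0$. It fixes $u$ and $v$, and multiplies $w_0$ by a character $N$ which maps onto $\mu_d$. At most one $y_i$ vanishes at a point of $C_0$, so $\ker N$ acts freely on $C_0$. The quotient is the smooth plane curve $\psi_0w_0^d=\psi$. All of this descends to $k$, the Galois group permuting the $y_i$ as it permutes the $\theta_i$.

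Let $G$ act on the finite scheme $\Sigma=\{\sigma: a\sigma^d=\psi_0\}$ through $N^{-1}$, and put $w=\sigma w_0$. Then $G$ acts freely on $C_0\times\Sigma$, with quotient $C$. Let $E^\circ$ be the open subset on which $G$ acts freely in a faithful representation $E$, and consider
\[
(C_0\times\Sigma\times E^\circ)/G\longrightarrow\Omega=(\Sigma\times E^\circ)/G .
\]
The variety $\Omega$ is geometrically integral. The generic fibre $C_1$ is a twisted form of $C_0$, whose coordinate ring $A$ is a twisted form of $A_0$ containing $u,v,w$. The projection $\pi\colon C_1\to C_{k(\Omega)}$ is finite and \'etale.

The total space of the family is open in a vector bundle over $C$. By (b) and (c) of \S\ref{coeff}, the map $\pi^*\colon G_\Delta(C\times W)\to G_{\Delta(\Omega)}(C_1\times W)$ is surjective. The determinant of $\pi_*\OO$ is $2$-torsion, so $[\pi_*\OO]=\deg\pi$ in $K^0\otimes\QQ$. Thus $\pi^*$ multiplies Hilbert polynomials by $\deg\pi$, and it preserves $\eps$.

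It follows that $\eps$ is integral on $C_1$. If $\Delta(\Omega)$ has length $l$, then the tensor product of its simple module with $\OO_{C_1}$ has $\eps=1/l$. Hence $\Delta(\Omega)$ is a division ring, and we conclude by applying Lemma \ref{tilt} to $C_1$ over it.
\end{proof}

We shall need roots which can be deformed together with the form. If $B$ is a standard graded $k$-algebra, we write $\xi$ both for a system of coordinates on $B_d$ and for the universal element of $B_d\otimes k[[\xi]]$.

\begin{definition}\label{root}
Let $\Delta'$ be an extension of $\Delta$, and let $f\in B_d\otimes k'$. A \emph{flexible root} of $f$ over $B$ consists of:

\smallskip
{\bf 1.} a finite commutative graded $B\otimes k'[[\xi]]$-algebra $B'(\xi)$, obtained by adjoining variables of degree one subject to relations of degree at most two;

{\bf 2.} a graded $B\otimes k'[[\xi]]$-algebra homomorphism $B'(\xi)\to Z[[\xi]]\otimes_kB$;

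{\bf 3.} an element $t(\xi)\in B'(\xi)_1$ with $t(\xi)^d=f+\xi$.
\end{definition}

We put $B'=B'(0)$ and $t=t(0)$. If $N$ is a $\Delta\otimes B$-module, then $Z\otimes B$ acts on $N'=\Delta'\otimes_\Delta N$ on the right, by $(\delta\otimes x)(z\otimes b)=\delta z\otimes bx$. This makes $N'$ a $\Delta'\otimes_{k'}B'$-module, functorially in $N$. A flexible root over $B$ induces one over each graded quotient of $B$.

\begin{theorem}\label{roots}
Let $P$ be a polynomial ring over $k$, let $\Lambda\subseteq P_d$ be a subspace, and let $Y\subseteq\Proj P$ be its reduced base locus. Suppose that $\chi(\Gamma/[d]_Y)\in\ZZ$ for all $\Gamma\in G_\Delta(Y)$. Then, over some extension $\Delta'$, there is a flexible root of an element $f\in\Lambda\otimes k'$ which is generic, in the sense that its coordinates are algebraically independent over $k$. Moreover, for every $W$ over $k$, the Hilbert polynomial of any $\Delta'$-sheaf on $W$ has the form
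\begin{equation}\label{shape}
\chi(\Gamma_0(\mathbf i))+\chi(\Gamma_1\otimes\OO_W(\mathbf i)/[d]_Y),\qquad\Gamma_0\in G_\Delta(W),\quad\Gamma_1\in G_\Delta(Y\times W).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: a family of curves.} We view a functional $\varphi$ on $P_d$, with values in any extension field of $k$, as the form $\ell\mapsto\varphi(\ell^d)$ on $P_1$. It is a multiple of the evaluation at a point if and only if this form is a multiple of a $d$th power. This can be tested on all pencils in $P_1$. Since each test is a closed condition, finitely many pencils defined over $k$ suffice. Choose pairs $(\ell_j,m_j)$ of linear forms spanning such pencils, sufficiently many that the forms of degree $d$ in these pairs span $P_d$. List each pair $d+2$ times.

Take a rooted binary tree whose leaves are the indices $j$. Let $\mathcal P$ be the vector space of families consisting of a scalar $a_\gamma$ for each vertex $\gamma$ and a binary form $\psi_j$ of degree $d$ for each leaf, subject to $\sum\psi_j(\ell_j,m_j)\in\Lambda$. To each vertex we attach the equation
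\begin{equation}\label{eqs}
a_jw_j^d=\psi_j(u_j,v_j)\quad\text{for a leaf $j$},\qquad a_\gamma w_\gamma^d=a_{\gamma'}u_\gamma^d+a_{\gamma''}v_\gamma^d\quad\text{if $\gamma$ has children $\gamma',\gamma''$}.
\end{equation}
Over $k(\mathcal P)$ these equations define plane curves $C_\gamma$. Any $d+1$ of the $d+2$ forms attached to one pair can be chosen freely. Hence the $C_\gamma$ are curves as in Lemma \ref{gate}, and the forms $\psi_j(\ell_j,m_j)$ span $P_d\otimes k(\mathcal P)$.

\smallskip
\emph{Step 2: for every $\Gamma\in G_{\Delta(\mathcal P)}(\prod C_\gamma\times W)$, the polynomial $\chi(\Gamma\otimes\OO_W(\mathbf i)/\prod[d]_{C_\gamma})$ has the form \eqref{shape}.}

Let $\Pi=\prod_\gamma\PP^2$, and let $\Pi^\circ$ be the open set on which $(u_\gamma,v_\gamma)\ne(0,0)$ for all $\gamma$. The equations \eqref{eqs} are linear on $\mathcal P$, so they give a map
\[
\Theta\colon\mathcal P\otimes\OO_\Pi\longrightarrow\mathcal E=\textstyle\bigoplus_\gamma\OO_\gamma(d).
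\]
Let $\mathcal V\subseteq\Pi\times\mathcal P$ be its zero scheme. Its generic fibre over $\mathcal P$ is $\prod C_\gamma$, which lies in $\Pi^\circ$.

A \emph{relation} at a point of $\Pi^\circ$ is a functional $(c_\gamma)$ on the fibre of $\mathcal E$ which kills the image of $\Theta$. Fix homogeneous coordinates for the point. The terms in the $\psi_j$ show that there is a unique functional $\varphi$ on $P_d$, vanishing on $\Lambda$, such that
\[
\varphi(\psi(\ell_j,m_j))=c_j\,\psi(u_j,v_j)\quad\text{for all leaves $j$ and all binary forms $\psi$ of degree $d$}.
\]
The terms in the $a_\gamma$ give $c_{\gamma'}w_{\gamma'}^d=c_\gamma u_\gamma^d$ and $c_{\gamma''}w_{\gamma''}^d=c_\gamma v_\gamma^d$. Going from the leaves to the root, we see that $\varphi$ determines the relation. By the choice of the pencils, a non-zero $\varphi$ is a multiple of the evaluation at a point of $Y$. The sum of two independent evaluations is not of this kind, so the space of relations has dimension at most one. If we scale $\varphi$ to be an evaluation, the same equations show that every $c_\gamma$ is a $d$th power $b_\gamma^d$ in the residue field.

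Let $V\subseteq\Pi$ be an integral closed subvariety meeting $\Pi^\circ$. We attach to it a birational projective morphism $\tilde V\to V$ and a subbundle $\mathcal K\subseteq\mathcal E_{\tilde V}$ which contains the image of $\Theta$ and generically equals it. If there is no non-zero relation at the generic point of $V$, take $\tilde V=V$ and $\mathcal K=\mathcal E$. Otherwise, choose $\tilde V$ so that $\varphi$ defines a morphism $\nu\colon\tilde V\to Y$, and $(b_\gamma)$ defines a surjection of $\bigoplus\OO_\gamma(1)$ onto a line bundle $\mathcal H$. Let $\mathcal K_1$ be its kernel. The $d$th powers of its components give a surjection $\mathcal E\to\mathcal H^d$, and we let $\mathcal K$ be the kernel of this.

The map $\Theta$ gives a section of $\mathcal K$ on $\tilde V\times\mathcal P$, whose zero scheme is the preimage of $\mathcal V$. Tensoring its Koszul complex with a class $\Gamma'\in G_\Delta(\tilde V\times W)$ and pushing forward, we obtain a class in $G_\Delta(\mathcal V\times W)$. Over a dense open subset of $V$, the scheme $\mathcal V$ is a vector bundle and this class is the pull-back of $\Gamma'$. By (b), (c) and Noetherian induction on $\Pi^\circ$, such classes generate $G_{\Delta(\mathcal P)}(\prod C_\gamma\times W)$. It is therefore enough to consider
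\begin{equation}\label{koszul}
\chi\Big(\tilde V\times W,\ \Gamma'\otimes\OO_W(\mathbf i)\cdot\lambda(\mathcal K)\big/\textstyle\prod[d]_{x_\gamma}\Big),
\end{equation}
where $x_\gamma=[\OO_\gamma(-1)]$ and $\lambda(\mathcal K)=\sum(-1)^p[\wedge^p\mathcal K^\vee]$.

If $\mathcal K=\mathcal E$, then $\lambda(\mathcal K)/\prod[d]_{x_\gamma}=\prod(1-x_\gamma)$, and \eqref{koszul} is a term of the first kind in \eqref{shape}.

In the other case, put $h=[\mathcal H^{-1}]$. The class $[\mathcal K^\vee]=\sum x_\gamma^d-h^d$ is the $d$th Adams operation of $[\mathcal K_1^\vee]=\sum x_\gamma-h$. The splitting principle gives
\[
\lambda(\mathcal K)\,[d]_h=\lambda(\mathcal K_1)\textstyle\prod[d]_{x_\gamma}.
\]
At every point over $\Pi^\circ$, the surjection $\mathcal E\to\mathcal H^d$ is a non-zero relation. There $\varphi$ embeds $\mathcal H^{-d}$ as a subbundle of $P_d^\vee\otimes\OO$, and so $\mathcal H^d\cong\nu^*\OO(d)$. Thus $h$ and $[\nu^*\OO(-1)]$ agree in $K^0\otimes\QQ$ over $\Pi^\circ$. At the generic point of $\mathcal P$, the Koszul homology is supported over $\Pi^\circ$. Hence \eqref{koszul} does not change if we multiply the class by $[d]_h/[d]_Y$. It then becomes $\chi(\Gamma'\otimes\OO_W(\mathbf i)\cdot\lambda(\mathcal K_1)/[d]_Y)$, which is a term of the second kind.

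\smallskip
\emph{Step 3: the root.} Number the curves $C_1,C_2,\dots$, and apply Lemma \ref{gate} to them in turn, starting from $\Delta(\mathcal P)$. After $l$ steps, every Hilbert polynomial on a product $W'$ over $k(\mathcal P)$ has the form $\chi(\Gamma\otimes\OO_{W'}(\mathbf i)/\prod_{\gamma\le l}[d]_{C_\gamma})$, with $\Gamma\in G_{\Delta(\mathcal P)}(C_1\times\dots\times C_l\times W')$. To check the hypothesis of the next step, take $W'=C_{l+1}$ and pull $\Gamma$ back to the product of all the curves. Since $\chi(\OO/[d]_{C_\gamma})=1$, the required integrality follows from Step 2, with $W$ a point, and from the assumption on $Y$. In the end we get $\Delta'$, and \eqref{shape} holds by Step 2.

We also get algebras $A_\gamma$ and homomorphisms $A_\gamma\to Z_\gamma[u_\gamma,v_\gamma]$, where the subrings $Z_\gamma\subseteq Z$ commute with one another. Let $a$ be the scalar attached to the root of the tree. Choose linear functions $\tau_j(\xi)$ with $\sum\tau_j(\xi)\psi_j(\ell_j,m_j)=a\xi$. Starting with $P\otimes k'[[\xi]]$ and going from the leaves to the root, tensor with $A_\gamma$ over the polynomial ring in $u_\gamma,v_\gamma$, using the substitutions
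\[
(u_j,v_j)=(1+\tau_j(\xi))^{1/d}(\ell_j,m_j),\qquad(u_\gamma,v_\gamma)=(w_{\gamma'},w_{\gamma''}).
\]
The resulting algebra is finite and has relations of degree at most two. It maps to $Z[[\xi]]\otimes P$ because the $Z_\gamma$ commute. By \eqref{eqs}, the element $w$ at the root has $d$th power $f+\xi$, where $f=a^{-1}\sum\psi_j(\ell_j,m_j)$. This $f$ is generic, since the sum map $\mathcal P\to\Lambda$ is surjective.
\end{proof}

\section{Anisotropic complete intersections}

The following condition allows us to apply Theorem \ref{roots} repeatedly.

\begin{definition}
Let $X$ be an embedded projective scheme over the centre of $\Delta$. We say that $X$ is \emph{$(d_1,\dots,d_m)$-anisotropic over $\Delta$} if
\[
\chi\big(\Gamma/[d_1]_{x_1}\cdots[d_m]_{x_m}\big)\in\ZZ\quad\text{for all }\Gamma\in G_\Delta(X^m),
\]
where $x_i$ is the class of $\OO(-1)$ on the $i$th factor.
\end{definition}

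For example, if $\Delta$ is a field and $X$ is finite, this says that the degree of every point of $X$ is divisible by $d_1\cdots d_m$.

For the rest of the section we assume \eqref{hyp}. Put $r=c+e=n-s$, and fix an integer $D\ge\max\{d_c,r\}$. Let $f_{c+1},\dots,f_r$ be forms of degree $d_{c+1}=\dots=d_r=D$ with indeterminate coefficients, and let $k_0$ be the field generated over $\CC$ by these coefficients. Then $f_1,\dots,f_r$ define a complete intersection $X\subseteq\PP^{n-1}_{k_0}$ of dimension $s-1$.

\begin{proposition}\label{lefschetz}
The scheme $X$ is $(d_1,\dots,d_r)$-anisotropic over $k_0$.
\end{proposition}

\begin{proof}
If $s=0$, then $X$ is empty. Suppose that $s=1$ and $\ff$ is prime. The family with generic fibre $X$ is a vector bundle over $\Proj R/\ff$, so $X$ is integral. It is thus a single point of degree $d_1\cdots d_r$, and we are done.

Now let $s\ge1$ and assume $(R_{2s-1})$. Then $X$ lies in the smooth locus $U$ of $\Proj R/\ff$. The scheme $X^r$ is the generic fibre of the incidence scheme of $r$ points of $U$ and $e$ forms of degree $D$ vanishing at them. Stratify $U^r$ according to which points coincide. Any $q\le r$ distinct points impose independent conditions on forms of degree $D$, so the incidence scheme is a vector bundle over each stratum. Hence $G_{k_0}(X^r)$ is generated by push-forwards, along diagonal embeddings $X^q\to X^r$, of restrictions of classes $\Gamma\in K^0(U^q)$. We must prove that $\chi(X^q,\Gamma/\prod_i[d_i]_{x_{a(i)}})$ is an integer, where $a(i)\in\{1,\dots,q\}$.

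This number does not change if we specialize $f_{c+1},\dots,f_r$ to general complex forms. Then $X$ is smooth. It is contained in $X'=V(f_1,\dots,f_{r-s})$, which is a smooth complete intersection of dimension $2s-1$ lying in $U$. By the Lefschetz theorem \cite[\S3.1]{La2}, the pair $(\PP^{n-1},X')$ is $(2s-1)$-connected. So the inclusion of a linear $\PP^{s-1}$ in $\PP^{n-1}$ is homotopic to a map into $X'$. Since $X$ has real dimension $2s-2$, its inclusion in $\PP^{n-1}$ is homotopic to a map into $\PP^{s-1}$. The composite $X\to\PP^{s-1}\to X'$ is homotopic to the inclusion inside $\PP^{n-1}$, and hence, by connectivity, inside $X'$.

It follows that, in topological $K$-theory, the restriction of $\Gamma$ to $X^q$ comes from $(\PP^{s-1})^q$. It is therefore an integer polynomial in $x_1,\dots,x_q$. By Hirzebruch-Riemann-Roch we may assume that it is a monomial, and then the Euler characteristic is a product of $q$ factors. Each factor is a value of the Hilbert polynomial of a series $(1-z)^{-s}\prod(1+z+\dots+z^{d_i-1})$, the product being over some of the indices $i$. Such values are integers.
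\end{proof}

We now remove the equations $f_r,f_{r-1},\dots$ one at a time, replacing each of them by a linear form.

\begin{definition}\label{model}
Let $0\le m\le r$. A \emph{model of level $m$} is a triple $(\Delta,B,M)$. Here $\Delta$ is a division ring with centre $k\supseteq k_0$, the ring $B$ is a finite commutative graded $R\otimes k$-algebra obtained by adjoining variables of degree one subject to relations of degree at most two, and $M$ is a graded $\Delta\otimes B$-module. We require that:

\smallskip
{\bf 1.} $M\cong\Delta[z_1,\dots,z_{s+m}]$ as a graded module over this ring, where the $z_l$ are some of the variables of $R$;

{\bf 2.} $f_1,\dots,f_m$ is an $M$-regular sequence, and the image of $\Proj B/(f_1,\dots,f_m)$ in $\PP^{n-1}_k$ is contained in $X$ as a set;

{\bf 3.} $X$ is $(d_1,\dots,d_m)$-anisotropic over $\Delta$.

\smallskip
For $m\ge1$, an \emph{admissible root} is a flexible root over $B$ of a form $f=\sum_{i\le m}b_if_i$ of degree $d_m$, with $b_i\in B\otimes k'$ and $0\ne b_m\in k'$, such that $X$ is $(d_1,\dots,d_{m-1})$-anisotropic over $\Delta'$.
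\end{definition}

By Proposition \ref{lefschetz}, the triple $(k_0,R\otimes k_0,R\otimes k_0)$ is a model of level $r$.

\begin{lemma}\label{descent}
Every model of level $m\ge1$ has an admissible root. For every admissible root, the triple $(\Delta',B'/(t),M'/M't)$ is a model of level $m-1$.
\end{lemma}

\begin{proof}
Write $B=P/Q$, where $P\supseteq R\otimes k$ is a polynomial ring and $Q$ is generated in degrees at most two. Put $d=d_m$ and $\Lambda=(Q+(f_1,\dots,f_m))_d$. All the generators of this ideal have degree at most $d$. So the base locus $Y$ of $\Lambda$ maps to $X$, compatibly with $\OO(1)$.

Given $\Gamma\in G_\Delta(Y)$, push $\Gamma\cdot\prod_{i<m}[d_i]_Y$ forward along the diagonal map $Y\to X^m$. Anisotropy gives $\chi(\Gamma/[d]_Y)\in\ZZ$, so Theorem \ref{roots} applies. We obtain a flexible root of a generic element of $\Lambda$, and for this element $b_m\ne0$.

Take $W=X^{m-1}$ in \eqref{shape} and divide by $\prod_{i<m}[d_i]_{x_i}$. The second term takes integer values, as one sees by pushing forward to $X^m$. So does the first: this is clear for $m=1$, and for $m>1$ we multiply by $[d]_{x_1}$ and push forward along the map $X^{m-1}\to X^m$ which repeats the first coordinate. Thus the root is admissible.

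Now take any admissible root. On $M'/(f_1,\dots,f_{m-1})M'$ we have $t^d=b_mf_m$. Hence $f_1,\dots,f_{m-1},t$ is $M'$-regular, and, being homogeneous, it is regular in any order. The element $t$ acts on $M'=\Delta'[z_1,\dots,z_{s+m}]$ as right multiplication by a non-zero linear form. If this form involves $z_l$, then $M'/M't$ is free of rank one over the remaining variables. Finally, $f_m$ vanishes in $B'/(t,f_1,\dots,f_{m-1})$, which gives the second part of condition 2.
\end{proof}

The next result is our restriction theorem. It says that one factor $t$ can be exchanged for any linear form, as happens for the last variable in a strongly stable ideal.

\begin{proposition}\label{restriction}
Let $(\Delta,B,M)$ be a model of level $m\ge1$. Let $J$ be a graded submodule of $N=M/(f_1,\dots,f_{m-1})M$, and fix $j$. There is an admissible root such that, for $1\le a<d_m$ and $x\in N'_{j-a}$,
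\[
xt^a\in J'\quad\Longrightarrow\quad x\ell t^{a-1}\in J'+N't^a\ \text{ for all }\ell\in B'_1 .
\]
\end{proposition}

\begin{proof}
Put $d=d_m$. Choose an admissible root, of a form $f$, for which the integer
\begin{equation}\label{max}
\textstyle\sum_{a=1}^{d-1}\dim(J'+N't^a)_j
\end{equation}
is as large as possible. We shall compare it with a deformation.

\smallskip
\emph{Step 1: two auxiliary roots.} Write $B'(\xi)=(P'\otimes k'[[\xi]])/Q(\xi)$, where $P'\supseteq R\otimes k'$ is a polynomial ring and $Q(\xi)$ is generated in degrees at most two. Since $B'$ is finite over $R\otimes k'$, the space $\Lambda'=Q(0)_d+R_d\otimes k'$ has no base points. Theorem \ref{roots} gives an extension $\Delta''$ of $\Delta'$, with centre $k''$, and a flexible root $v$ over $P'$ of a generic element $q+g$ of $\Lambda'$. Here $q\in Q(0)_d\otimes k''$ and $g\in R_d\otimes k''$.

Write the image of $v$ as $\sum\gamma_i\otimes\ell_i$, where $\ell_i\in P'_1$, and the $\gamma_i$ centralize $\Delta'$ and are linearly independent over $k'$. The $\ell_i$ span $P'_1$. Otherwise they would have a common projective zero defined over $k'$. The generic element $v^d$ of $\Lambda'$ would vanish there, and this would be a base point.

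Next apply Theorem \ref{roots} to $\langle U^d,V^d\rangle\subseteq k''[U,V]$. We get an extension $\Delta'''$ of $\Delta''$, with centre $k'''$, and a root $w$ of $\mu U^d+\nu V^d$, where $\mu\nu\ne0$. Its image is $\alpha U+\beta V$, where $\alpha$ and $\beta$ centralize $\Delta''$, and $\alpha^d=\mu$. We claim that
\[
\kappa_a=\textstyle\sum_{i=0}^{a-1}\alpha^i\beta\alpha^{a-1-i}\ne0\qquad\text{for }1\le a<d .
\]
We have $\alpha\kappa_a-\kappa_a\alpha=\alpha^a\beta-\beta\alpha^a$. So if $\kappa_a=0$, then $\beta$ commutes with $\alpha^b$, where $b=\gcd(a,d)<d$. In the domain $\Delta'''[U,V]$ this gives
\[
\textstyle\prod_{\zeta^{d/b}=1}\big((\alpha U+\beta V)^b-\zeta\alpha^bU^b\big)=\nu V^d .
\]
The factors with $\zeta\ne1$ have positive degree in $U$, which is impossible.

\smallskip
\emph{Step 2: the deformation.} Lift $q$ to $q(\xi)\in Q(\xi)_d\otimes k''$. Let $\eta$ be a central indeterminate, and put
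\[
\xi'=\mu^{-1}(\xi-\nu\eta^dg),\qquad\xi''=q(\xi')-q .
\]
The coordinates of $\xi'$ and $\xi''$ lie in the maximal ideal of $k'''[[\eta,\xi]]$. Over this ring, tensor $B'(\xi')$ with the algebra of the root $v(\xi'')$, over $P'$. In the result we have $v(\xi'')^d=g+q(\xi')=g$. Then tensor with the algebra of $w$, by means of $U=t(\xi')$ and $V=\eta v(\xi'')$. The image $\tilde t(\xi)$ of $w$ satisfies
\[
\tilde t(\xi)^d=\mu(f+\xi')+\nu\eta^dg=\mu f+\xi .
\]
The coefficients of the three roots lie in mutually commuting subrings, so their homomorphisms combine. We have thus constructed a flexible root of $\mu f$ over $B$, with division ring $\Delta'''((\eta))$. Both base loci in Step 1 are empty, so this root is admissible by \eqref{shape} and Lemma \ref{laurent}. Since $d\ge2$, its action at $\xi=0$ satisfies
\[
\tilde t\equiv\alpha t+\eta\beta v,\qquad\tilde t^{\,a}\equiv\alpha^at^a+\eta\,\kappa_at^{a-1}v\pmod{\eta^2}.
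\]

\smallskip
\emph{Step 3: comparison of ranks.} Extend scalars to $\Delta'''[[\eta]]$, and consider
\[
\Phi=\Phi_0+\eta\Phi_1+\cdots\colon J_j\oplus N_{j-a}\longrightarrow N_j,\qquad(y,x)\mapsto y+x\tilde t^{\,a}.
\]
Right multiplication by $\alpha$ or by $\kappa_a$ is bijective on every space extended from $\Delta'$. Hence the image of $\Phi_0$ is the extension of $E=(J'+N't^a)_j$. For each $a$, the rank of $\Phi$ over $\Delta'''((\eta))$ is at least the rank of $\Phi_0$. By the maximality of \eqref{max}, equality holds for each $a$. Every element of $\ker\Phi_0$ therefore lifts to $\ker\Phi$, and so $\Phi_1(\ker\Phi_0)\subseteq\operatorname{im}\Phi_0$.

Let $x\in N'_{j-a}$ with $xt^a\in J'$. Then $(-xt^a\alpha^a,x)\in\ker\Phi_0$, so $xt^{a-1}v\kappa_a$ lies in the extension of $E$. Since $\kappa_a\ne0$, the same is true of $xt^{a-1}v=\sum\gamma_i\otimes x\ell_it^{a-1}$. The $\gamma_i$ are linearly independent over $\Delta'$, hence $x\ell_it^{a-1}\in E$ for all $i$. As the $\ell_i$ span $B'_1$, the proof is complete.
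\end{proof}

\begin{theorem}\label{growth}
If $(\Delta,B,M)$ is a model of level $m$, then $M/(f_1,\dots,f_m)M$ has lex growth of type $T(\infty^s,d_1,\dots,d_m)$.
\end{theorem}

\begin{proof}
The module has the right Hilbert function by Definition \ref{model}. We argue by induction on $m$. If $m=0$, a submodule is a left ideal of $\Delta[z_1,\dots,z_s]$. Its leading monomials span a monomial ideal with the same Hilbert function, and Macaulay's theorem applies.

Let $m\ge1$ and $d=d_m$. Let $J$ be a graded submodule of $N=M/(f_1,\dots,f_{m-1})M$ containing $f_mN$. Fix $j$, and choose a root as in Proposition \ref{restriction}. By Lemma \ref{descent} and induction, $N'/N't$ has lex growth of type $T'=T(\infty^s,d_1,\dots,d_{m-1})$.

Let $J^{(a)}$ be the image of $J':t^a$ in $N'/N't$. These submodules increase with $a$. Since $t$ is regular on $N'$ and $N't^d=f_mN'$, we have
\[
\dim(J/f_mN)_l=\textstyle\sum_{a=0}^{d-1}\dim J^{(a)}_{l-a}\qquad\text{for all }l.
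\]
Put $p_a=\dim J^{(a)}_{j-a}$. For $1\le a<d$, Proposition \ref{restriction} says that $J^{(a)}_{j-a}B'_1\subseteq J^{(a-1)}$. Applying the inductive hypothesis to the submodule generated by $J^{(a)}_{j-a}$, we get $p_{a-1}\ge\phi'_{j-a}(p_a)$. Moreover $\dim J^{(0)}_{j+1}\ge\phi'_j(p_0)$, and $\dim J^{(a)}_{j+1-a}\ge p_{a-1}$ for $a\ge1$. Lemma \ref{numerical} now yields
\[
\dim(J/f_mN)_{j+1}\ge\phi'_j(p_0)+p_0+\dots+p_{d-2}\ge\phi_j\big(\dim(J/f_mN)_j\big).\qedhere
\]
\end{proof}

\section{Hilbert functions and local cohomology}

We return to an arbitrary field $K$ of characteristic zero. In the proof of the second part of the main theorem we compare successive saturated hyperplane sections, as is done for weakly stable ideals in \cite{SbSt}. Here the first $e$ hyperplanes are given by roots.

\begin{theorem}\label{main}
Assume \eqref{hyp}, and let $I\supseteq\ff$ be a homogeneous ideal. Then:

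\smallskip
{\bf 1.} there is a unique lex-ideal $L$ of $T_s$ such that $R/I$ and $T_s/L$ have the same Hilbert function;

{\bf 2.} $h^i(R/I)_j\le h^i(T_s/L)_j$ for all $i$ and $j$.
\end{theorem}

\begin{proof}
The ideals are defined over a finitely generated subfield of $K$, which embeds in $\CC$. The hypotheses and conclusions are unaffected by field extensions, so we may assume $K=\CC$.

\smallskip
1. Given $j$, choose $D>j+1$ in Section 3. By Theorem \ref{growth}, the ring $(R\otimes k_0)/(f_1,\dots,f_r)$ has lex growth of type $T(\infty^s,d_1,\dots,d_c,D^e)$. In degrees less than $D$, these two rings coincide with $(R/\ff)\otimes k_0$ and $T_s$. Hence $\dim(I/\ff)_{j+1}\ge\phi_j(\dim(I/\ff)_j)$, where $\phi$ refers to $T_s$.

\smallskip
2. Let $\rho\ge0$ bound the regularities of $R/I$ and $T_s/L$, and choose $D>\rho+n+1$. For a module $F$, put $\overline F=F/H^0_\mm(F)$. For a function $h$ on $\ZZ$ which vanishes in large degrees, put
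\[
(\sigma h)(j)=\textstyle\sum_{l>j}h(l),\qquad(\nabla h)(j)=h(j)-h(j-1),
\]
so that $\sigma\nabla h=-h$.

\smallskip
\emph{Sections of $T_s/L$.} Let $z_1,\dots,z_{n-c}$ be the non-nilpotent variables of $T_s$, from the last to the first, and put $T^{(i)}=T_s/(z_1,\dots,z_i)$. The saturation of a lex-ideal $L'$ of $T^{(i-1)}$ is $L':z_i^\infty$, and it is a lex-ideal generated by monomials not involving $z_i$. Put $E_0=T_s/L$ and $E_i=\overline E_{i-1}/z_i\overline E_{i-1}$. Then $\overline E_i=T^{(i)}/L_i$ for a saturated lex-ideal $L_i$, and $\overline E_{i-1}=E_i[z_i]$. Thus $h^l(E_{i-1})=\sigma h^{l-1}(E_i)$ for $l\ge1$, and
\begin{equation}\label{lexside}
h^i(T_s/L)=\sigma^ih^0(E_i).
\end{equation}

\emph{Sections of $R/I$.} We construct modules $N_i$ and quotients $F_i$ of them, starting from $N_0=(R/\ff)\otimes k_0$ and $F_0=(R/I)\otimes k_0$. After an extension of scalars, they will satisfy
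\[
N_i=N_{i-1}/N_{i-1}\theta_i,\qquad F_i=\overline F_{i-1}/\overline F_{i-1}\theta_i,
\]
where $\theta_i$ has degree one and is regular on $N_{i-1}$ and on $\overline F_{i-1}$. Moreover, $N_i$ will have lex growth of type $T^{(i)}$ in degrees less than $D$.

For $i\le e$, let $\theta_i$ be the root constructed in the proof of Lemma \ref{descent}, which leads from the model of level $r-i+1$ to a model $(\Delta_i,B_i,M_i)$ of level $r-i$. Then $N_i=M_i/\ff M_i$, and Theorem \ref{growth} gives the assertion on its growth. We have to check that $\theta_i$ is regular on $\overline F_{i-1}$.

The power $\theta_i^D$ acts on $N_{i-1}$ as $g_i=\sum_{c<l\le r-i+1}a_{il}f_l$, where the $a_{il}$ are central and algebraically independent over $k_0$. The matrix $(a_{il})$ is invertible, so the coefficients of $g_1,\dots,g_e$ are algebraically independent over $\CC$. These forms are therefore a regular sequence on the sheaf associated with $R/I$.

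Suppose inductively that the sheaf of $R/(I,g_1,\dots,g_{i-1})$, with scalars extended, has a finite filtration whose factors are twists of the sheaf of $F_{i-1}$. Then $g_i$ is injective on the first factor. Hence $g_i$, and so $\theta_i$, is regular on $\overline F_{i-1}$. Reducing the filtration modulo $g_i=\theta_i^D$ and refining it by the powers of $\theta_i$, we obtain the same statement for $i$.

For $i>e$, let $\theta_i\in R_1$ be a general linear form. By Definition \ref{model} we have $H^l_\mm(N_e)=0$ for $l<s$. A Noetherian $\Delta_e\otimes R$-module has finitely many associated primes in $R$, so $\theta_i$ is regular on both modules. The kernel of $N_e\to N_i$ has the Hilbert function of the lex-ideal $(X_1,\dots,X_{i-e})$ of $T^{(e)}$. The quotient by this ideal is isomorphic to $T^{(i)}$, with the same order on monomials. Hence $N_i$ has lex growth of type $T^{(i)}$.

\smallskip
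\emph{Comparison.} The long exact sequences of local cohomology show that all $E_i$ and $F_i$ have regularity at most $\rho$, and that $h^l(F_{i-1})\le\sigma h^{l-1}(F_i)$ for $l\ge1$. Thus
\begin{equation}\label{ourside}
h^i(R/I)\le\sigma^ih^0(F_i).
\end{equation}
Put $\delta_i(j)=\dim(\overline F_i)_j-\dim(\overline E_i)_j$ and $\delta_{-1}=0$. The Hilbert functions of $F_i$ and $E_i$ differ by $\nabla\delta_{i-1}$, so
\begin{equation}\label{delta}
h^0(E_i)-h^0(F_i)=\delta_i-\nabla\delta_{i-1}.
\end{equation}
By induction, $\delta_i(j)=0$ for $j>\rho+i$.

We claim that $\delta_i\ge0$. For $i=n-c$ both saturated modules vanish. For $i<n-c$, the kernel of $N_i\to\overline F_i$ has, in degrees less than $D$, the Hilbert function of a lex-ideal $L'$ of $T^{(i)}$. This ideal agrees with $L_i$ in degree $\rho+n+1$. If $\delta_i(j)<0$, then $j\le\rho+i$, and there is a monomial of degree $j$ in $L'$ but not in $L_i$. The same holds for its products with the powers of $z_{i+1}$, because $L_i$ is saturated. This is a contradiction, and the claim follows.

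For $i=0$, the desired inequality is now given by \eqref{delta}. For $1\le i\le n-c$, formulas \eqref{lexside}, \eqref{ourside} and \eqref{delta} give
\[
h^i(T_s/L)-h^i(R/I)\ge\sigma^i\delta_i+\sigma^{i-1}\delta_{i-1}\ge0 .
\]
For $i>n-c$ both sides vanish.
\end{proof}

The theorem is optimal. The examples come from a distraction, in the sense of \cite{BiCoRo}.

\begin{proposition}\label{sharp}
There is a complete intersection $\ff$ of degrees $d_1,\dots,d_c$, with $R/\ff$ satisfying $(R_{2s-1})$, which has the following property. For every lex-ideal $L$ of $T_s$ there is a homogeneous ideal $I\supseteq\ff$ such that $R/I$ and $T_s/L$ have the same Hilbert function, and $h^i(R/I)_j=h^i(T_s/L)_j$ for all $i$ and $j$. If $n-c\le2s+1$, then $\Proj R/\ff$ is smooth.
\end{proposition}

\begin{proof}
Rename the variables $x_1,\dots,x_s,t_1,\dots,t_c,y_1,\dots,y_e$. Choose general linear forms $m_{ik}\in K[y]$ and general forms $h_{il}\in R_{d_i-1}$, and put
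\[
f_i=\prod_{0\le k<d_i}(t_i-m_{ik})+\sum_{l=1}^sx_lh_{il}.
\]
Modulo $(x,y)$ we have $f_i=t_i^{d_i}$. Hence the $f_i$ form a regular sequence, and the map
\[
\iota\colon T_s\to R/\ff,\qquad x^at^by^{a'}\mapsto x^ay^{a'}\prod_i\prod_{0\le k<b_i}(t_i-m_{ik}),
\]
is an isomorphism of graded $K[x,y]$-modules.

We show that $\iota(L)$ is an ideal. Let $u=x^at^by^{a'}\in L$. If $b_i<d_i-1$, then $(t_i-m_{ib_i})\iota(u)=\iota(t_iu)$. If $b_i=d_i-1$, this product lies in $x^a(x_1,\dots,x_s)R/\ff$. It is then a combination of elements $\iota(v)$ with $v>u$ and $\deg v=\deg u+1$, and such $v$ belong to $L$ by \eqref{greedy}. Thus $\iota(L)=I/\ff$ for an ideal $I$, and $R/I\cong T_s/L$ over $K[x,y]$. Since local cohomology can be computed over this Noether normalization, the equalities follow.

It remains to bound the singular locus of the affine cone $V(\ff)$. By Bertini's theorem it lies in $\{x=0\}$. Consider the non-zero points of $V(\ff,x)$ at which exactly $p$ of the $c$ products have two or more vanishing factors. They form a set of dimension at most $e-p$. At such a point, the Jacobian matrix has rank $c$ if and only if the corresponding $p\times s$ submatrix of $(h_{il})$ has rank $p$. For $p\ge1$ this fails in codimension $\max\{s-p+1,0\}$. Hence, away from the vertex, the singular locus has dimension at most $e-s-1$, that is, codimension at least $2s+1$. The vertex has codimension $n-c\ge2s$, and both assertions follow.
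\end{proof}

\begin{corollary}\label{smooth}
Let $c<n$ and $s=\lfloor(n-c)/2\rfloor$. For a function $H\colon\mathbb N\to\mathbb N$, the following are equivalent:

\smallskip
{\bf (i)} $H$ is the Hilbert function of $R/I$, for some homogeneous ideal $I$ containing the ideal of a smooth complete intersection of degrees $d_1,\dots,d_c$ in $\PP^{n-1}$;

{\bf (ii)} $H$ is the Hilbert function of $T_s/L$, for a lex-ideal $L$ of $T_s$.

\smallskip
In this case, the maximum of $h^i(R/I)_j$ over the ideals in {\rm (i)} is $h^i(T_s/L)_j$, and one ideal attains it for all $i$ and $j$. In particular, if $H\neq0$, the largest regularity is $\reg T_s/L$ and the smallest depth is $\depth T_s/L$.

If $n-c\ge2$, the same statements hold for geometrically integral complete intersections, with $s=1$.
\end{corollary}

\begin{proof}
The coordinate ring of a smooth complete intersection satisfies $(R_{n-c-1})$, so we may combine Theorem \ref{main} and Proposition \ref{sharp}. For $s=1$, the ring constructed in that proposition is geometrically normal and connected, hence geometrically a domain.
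\end{proof}

\begin{remark}
{\bf (a)} Let $\ff$ define a geometrically integral curve, of degree $N=d_1\cdots d_c$. If $I/\ff$ contains two independent forms of degree $j$, then $L\supseteq X_1^{j-1}(X_1,X_2)$ in $T_1$. The two forms therefore have at most $(j-1)N+N/d_1$ common zeros on the curve. For a smooth curve this is Lazarsfeld's lower bound $(d_1-1)d_2\cdots d_c$ for the gonality \cite{La1}. In the same way, the segment of size $p+1$ bounds the degree of any linear series of dimension $p$.

{\bf (b)} We do not know whether the lex-ideals of $T_s$ also give the largest graded Betti numbers over $R$ when $s>0$, as they do for $s=0$ by \cite{OA2}. Nor do we know whether the rigidity theorem of \cite{SbSt} holds for the bounds of Theorem \ref{main}.
\end{remark}

\end{document}
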